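\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\eps}{\varepsilon}

\title{Monochromatic Finite Sums and Products of Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Hindman's finite sums and products conjecture over the semi-ring $T$ of nonzero polynomials with nonnegative integer coefficients and zero constant term, allowing polynomial shifts. In particular $\{x,y,xy,x+P_1(y),\dots,x+P_k(y)\}$ is partition regular over $T$ for all $P_1,\dots,P_k\in T$, which adds the term $y$ to a theorem of Alweiss. Specializing the variable gives a short proof of Hindman's conjecture over $\N$ from the polynomial Szemer\'edi theorem.
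\end{abstract}

\section{Introduction}\label{sec:intro}

A pattern of polynomial expressions is called \emph{partition regular} over a semi-ring if, however the semi-ring is finitely colored, the variables can be chosen so that all the expressions get one color. By Folkman's theorem \cite{grs}, the nonempty subset sums of $m$ variables form such a pattern over $\N$. Restricting a coloring to the powers of $2$ gives the same for subset products. Hindman \cite{hindman} conjectured that the sums and the products can be made monochromatic together. The first case is $\{x,y,x+y,xy\}$.

Moreira \cite{moreira} obtained $\{x,x+y,xy\}$ over $\N$. Density theorems and bounds in this direction were later found by Richter \cite{richter}, Green and Sawhney \cite{gs}, and Richter and Tsinas \cite{rt}. Over $\Q$, Bowen and Sabok \cite{bs} proved the first case of the conjecture and Alweiss \cite{alweissQ} proved all of it. In September 2026 a preprint of OpenAI \cite{openai} established the conjecture over $\N$, using the inverse theorem for the Gowers norms and the theory of nilsequences.

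Alweiss \cite{alweiss} introduced a more demanding setting. Call a polynomial in any number of variables \emph{good} if its coefficients are nonnegative integers and its constant term is zero, and write $T$ for the semi-ring of nonzero good polynomials in one variable $t$. This is the free semi-ring on one generator, so partition regularity over $T$ passes to $\N$ and to every other semi-ring. No implication from $\N$ back to $T$ is known. The main theorem of \cite{alweiss} is that
\[
\{x,\ xy,\ x+P_1(y),\ \dots,\ x+P_k(y)\}
\]
is partition regular over $T$ for all good $P_1,\dots,P_k$, with primitive recursive bounds. To our knowledge it has remained open whether $y$ can be added, even to $\{x,x+y,xy\}$. The proofs over $\Q$ divide by the variables, and the proof over $\N$ uses that the multiples of an integer have positive density. Neither tool is available in $T$.

We show that $y$ can be added, and that there may be any number of variables. Write $[m]=\{1,\dots,m\}$.

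\begin{theorem}\label{thm:main}
Let $r,m\in\N$ and let $\mathcal P$ be a finite set of good polynomials in $m$ variables. There is a finite set $F\subset T$ with the following property. For every $r$-coloring of $F$ there are distinct $y_1,\dots,y_m\in T$ such that the elements
\[
\prod_{l\in S}y_l\quad(\emptyset\ne S\subseteq[m])
\qquad\text{and}\qquad
y_l+P(y_1,\dots,y_m),
\]
where $l\in[m]$ and $P\in\mathcal P$ does not involve the first $l$ variables, all lie in $F$ and have the same color.
\end{theorem}

Taking $m=2$, or letting $\mathcal P$ consist of the subset sums, gives the following.

\begin{corollary}\label{cor:main}
For all good $P_1,\dots,P_k$, the pattern $\{x,y,xy,x+P_1(y),\dots,x+P_k(y)\}$ is partition regular over $T$. So is the pattern of all nonempty subset sums and subset products of $m$ distinct elements, for every $m$.
\end{corollary}

Substituting a large integer for $t$ recovers Hindman's conjecture over $\N$. Our argument does not rely on \cite{openai}. The only substantial results it quotes are the theorems of Ramsey and Folkman and the polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{bl}. In one respect we fall short of \cite{alweiss}: the set $F$ is computable, but we do not obtain primitive recursive bounds.

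The main step is to construct a random divisibility chain $a_1\mid a_2\mid\dots\mid a_n$ in $\Q[t]$. For $k<i$, the distribution of $a_i$ given $a_1,\dots,a_{i-1}$ should look unchanged when a prescribed multiple of $a_k$ is added. This cannot be literally true, since the addition usually destroys divisibility by $a_{i-1}$. We show that it can be made true for every test that is not told $a_{k+1},\dots,a_{i-1}$. The tools are the Chinese remainder theorem and a discrete construction of Kakeya type.

Several ideas come from earlier work. Divisibility chains appear in the main lemma of \cite{alweiss}. The plan of making additive shifts harmless by compensated rescalings, and then finishing with the theorems of Ramsey and Folkman, is from \cite{alweissQ}. Our final arrangement of indices is a variant of the one in \cite{openai}. Lemma~\ref{lem:local} substitutes for the Tur\'an--Kubilius and Elliott inequalities, which are used for sum-product patterns in \cite{richter,gs}. Lemma~\ref{lem:kakeya} is modeled on Besicovitch sets of curves \cite{sawyer}, and its proof is an induction in the style of Bergelson's PET method \cite{pet}.

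Section~\ref{sec:one} treats one level of the chain, where the main idea is easiest to see. Section~\ref{sec:general} builds the whole chain, and Section~\ref{sec:ramsey} deduces Theorem~\ref{thm:main}. Section~\ref{sec:discussion} contains some remarks and open problems.

\section{The one-level case}\label{sec:one}

Throughout, $R=\Q[t]$, and all probability distributions have finite support. We write $\mu(f)$ for the mean of $f$ under $\mu$, and we measure distances between distributions in total variation. A distribution is \emph{$\eps$-invariant} under a map if it is within $\eps$ of its image. On an abelian group, invariance under an element means invariance under translation by that element. For example, if $b_1,\dots,b_m$ are independent and uniform in $[M]$, then $\sum b_i\tau_i$ is $(1/M)$-invariant under each $\tau_i$.

Suppose we have many coprime moduli $p_\eta$. We want for each $\eta$ a distribution on the multiples of $p_\eta$, such that no single test can distinguish many of these from nearly invariant distributions. The distribution for $p_\eta$ must also be nearly invariant under certain multiples of $p_\eta$, which vary polynomially with $\eta$. The first lemma lets us make the translates by these multiples overlap heavily.

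\begin{lemma}\label{lem:kakeya}
For all integers $D,m\ge0$ and $C\ge1$ there is a finite nonempty set $Y\subset\Z$ with the following property. If $V$ is a $\Q$-vector space and $\sigma_1,\dots,\sigma_m:\Z\to V$ are polynomial maps of degree at most $D$, then there is a function $e:Y\to V$ such that each $\sigma_i+e$ takes at most $|Y|/C$ values on $Y$. Every dilate $\Lambda Y$ with $\Lambda\in\N$ has the same property.
\end{lemma}

\begin{proof}
The last sentence follows by considering the maps $\eta\mapsto\sigma_i(\Lambda\eta)$. Fix $C$, and induct on $D$ and then on $m$. If $D=0$ or $m=0$, take $Y=[C]$ and $e=0$. Otherwise let $Y'$ work for $(D,m-1)$ and let $Y''$ work for $(D-1,|Y'|)$. Dilate $Y''$ so that the sums $\eta+z$ with $\eta\in Y'$ and $z\in Y''$ are distinct, and let $Y$ be the set of these sums.

Let $V'$ be the space of polynomials in $z$ of degree less than $D$ with coefficients in $V$, and put
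\[
\Delta_{i,\eta}(z)=\sigma_i(z+\eta)-\sigma_i(z).
\]
Then $\eta\mapsto\Delta_{i,\eta}$ is a polynomial map into $V'$ of degree at most $D$. By the choice of $Y'$, there are $e_\eta\in V'$ such that, for each $i<m$, the polynomial $\Delta_{i,\eta}+e_\eta$ takes at most $|Y'|/C$ values as $\eta$ ranges over $Y'$. The $|Y'|$ polynomials $\Delta_{m,\eta}+e_\eta$ have degree less than $D$. So there is $e'':Y''\to V$ such that each $\Delta_{m,\eta}+e_\eta+e''$ takes at most $|Y''|/C$ values on $Y''$.

Define $e(\eta+z)=e_\eta(z)+e''(z)-\sigma_m(z)$. Then
\[
(\sigma_i+e)(\eta+z)=\Delta_{i,\eta}(z)+e_\eta(z)+e''(z)+\sigma_i(z)-\sigma_m(z).
\]
If $i<m$, this takes at most $|Y'|/C$ values for each fixed $z$. If $i=m$, it takes at most $|Y''|/C$ values for each fixed $\eta$. Either way there are at most $|Y|/C$ values in total.
\end{proof}

The index $\alpha$ in the next lemma will later record the lower levels of the chain. It is important that $\nu_\eta$ does not depend on it.

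\begin{lemma}\label{lem:local}
For all $D,m\ge 0$ and $\eps>0$ there is a finite nonempty set $Y\subset\Z$ which, together with its dilates, has the following property.

Let $A$ be a finite set, and let $p_{\alpha,\eta}$ $(\alpha\in A,\ \eta\in Y)$ be pairwise coprime nonzero elements of $R$ with product $Q$. Let $\sigma_1,\dots,\sigma_m:\Z\to R/Q$ be polynomial maps of degree at most $D$. For $\alpha\in A$, let $I_\alpha\subseteq[m]$ be such that $p_{\alpha,\eta}\mid\sigma_i(\eta)$ for all $i\in I_\alpha$ and $\eta\in Y$. Then there are distributions $\nu_\eta$ and $\mu_{\alpha,\eta}$ on $R/Q$ such that:
\begin{enumerate}[(a)]
\item $\nu_\eta$ is $\eps$-invariant under $\sigma_i(\eta)$ for every $i\in[m]$;
\item $\mu_{\alpha,\eta}$ is supported on the multiples of $p_{\alpha,\eta}$, and is $\eps$-invariant under $\sigma_i(\eta)$ for every $i\in I_\alpha$;
\item $\E_{\eta\in Y}|\mu_{\alpha,\eta}(f)-\nu_\eta(f)|\le\eps$ for every $\alpha\in A$ and every $f:R/Q\to[-1,1]$.
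\end{enumerate}
\end{lemma}

\begin{proof}
Take an integer $M\ge1/\eps$, let $B=[M]^m$, and take an integer $C\ge|B|/\eps^2$. Let $Y$ be given by Lemma~\ref{lem:kakeya} for $(D,|B|,C)$. We obtain $e:Y\to R/Q$ such that, for each $b\in B$, the function
\[
v_b(\eta)=e(\eta)+\sum_i b_i\sigma_i(\eta)
\]
takes at most $|Y|/C$ values on $Y$.

Choose $b$ and labels $\beta(\alpha,\eta)$ independently and uniformly from $B$. By the Chinese remainder theorem, define $W\in R/Q$ by
\[
W\equiv-v_{\beta(\alpha,\eta)}(\eta)\pmod{p_{\alpha,\eta}}\qquad(\alpha\in A,\ \eta\in Y).
\]
Let $\mathcal E_{\alpha,\eta}$ be the event that $b$ and $\beta(\alpha,\eta)$ agree in all coordinates outside $I_\alpha$. Let $\nu_\eta$ be the distribution of $W+v_b(\eta)$, and let $\mu_{\alpha,\eta}$ be its distribution conditional on $\mathcal E_{\alpha,\eta}$.

Part (a) holds because $b$ is independent of $W$. On $\mathcal E_{\alpha,\eta}$ we have
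\[
W+v_b(\eta)\equiv\sum_{i\in I_\alpha}\bigl(b_i-\beta(\alpha,\eta)_i\bigr)\sigma_i(\eta)\equiv0\pmod{p_{\alpha,\eta}}.
\]
Conditional on this event, the $b_i$ with $i\in I_\alpha$ are still uniform, and independent of each other and of the remaining choices. This proves (b).

For (c), fix $\alpha$ and $f$. The event $\mathcal E_{\alpha,\eta}$ has probability $1/q$, where $q=M^{m-|I_\alpha|}\le|B|$. Let $\theta_\eta\in\{\pm1\}$ be the sign of $\mu_{\alpha,\eta}(f)-\nu_\eta(f)$, and put $\xi_\eta=\theta_\eta(q1_{\mathcal E_{\alpha,\eta}}-1)$. Then
\[
\sum_{\eta\in Y}|\mu_{\alpha,\eta}(f)-\nu_\eta(f)|=\E\sum_{\eta\in Y}f\bigl(W+v_b(\eta)\bigr)\xi_\eta .
\]
Condition on $b$. The $\xi_\eta$ are now independent, with mean zero and variance less than $q$. Split $Y$ into the level sets $L_1,\dots,L_j$ of $v_b$, where $j\le|Y|/C$. On each of them $f(W+v_b(\eta))$ is one and the same random variable, bounded by $1$. So by the Cauchy--Schwarz inequality the conditional expectation is at most
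\[
\sum_{i\le j}\E\Bigl|\sum_{\eta\in L_i}\xi_\eta\Bigr|\le\sum_{i\le j}\sqrt{q|L_i|}\le\sqrt{qj|Y|}\le\eps|Y|.\qedhere
\]
\end{proof}

\section{The general case}\label{sec:general}

We now build a chain of any length. For a tuple $\s=(s_1,\dots,s_n)\in R^n$, write $a_i=s_1\cdots s_i$. A \emph{shift of level $k$}, where $k\ge1$, is a polynomial $\sigma\in\Q[t,X_1,\dots,X_k]$ divisible by $X_1\cdots X_k$. The zero polynomial is a shift of every level. We write $\sigma(\s)$ for the result of substituting $s_j$ for each $X_j$. An element of $R$ is \emph{positive} if its coefficients are nonnegative and its constant term is nonzero.

\begin{definition}
Let $\Sigma$ be a finite set of shifts. A random tuple $\s\in R^n$ is \emph{$(\Sigma,\eps)$-balanced} if
\begin{equation}\label{eq:balanced}
\Bigl|\E\,\phi(s_1,\dots,s_{i-1})\Bigl(f\bigl(s_1,\dots,s_k;a_i+\sigma(\s)\bigr)-f(s_1,\dots,s_k;a_i)\Bigr)\Bigr|\le\eps
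\end{equation}
for all $1\le k<i\le n$, all $\sigma\in\Sigma$ of level $k$, and all functions $\phi:R^{i-1}\to[-1,1]$ and $f:R^k\times R\to[0,1]$.
\end{definition}

A mixture of $(\Sigma,\eps)$-balanced tuples is again $(\Sigma,\eps)$-balanced.

\begin{proposition}\label{prop:balanced}
For all $n$, $\Sigma$ and $\eps>0$ there is a $(\Sigma,\eps)$-balanced random tuple of $n$ positive polynomials.
\end{proposition}

To append $s_{n+1}$ using Lemma~\ref{lem:local}, we need many versions of $s_1,\dots,s_n$ at once. We therefore induct on a stronger statement. Write $\zeta_{\le k}$ for $(\zeta_1,\dots,\zeta_k)$.

\begin{definition}
Let $Z_1,\dots,Z_n\subset\Z$ be finite and nonempty. A \emph{grid} of shape $(Z_1,\dots,Z_n)$ consists of an \emph{entry} $s_k(\zeta_{\le k})\in R$ of \emph{level} $k$ for each $k\in[n]$ and each $\zeta_{\le k}\in Z_1\times\dots\times Z_k$, such that:
\begin{enumerate}[(G1)]
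\item the entries are positive, and any two with different indices are coprime;
\item if $k<j$, then all entries of level $j$ are congruent to each other modulo every entry of level $k$;
\item $s_k(\zeta_{\le k})$ is an affine function of $\zeta_k$ when the other coordinates are fixed.
\end{enumerate}
Its \emph{tuple at position} $\zeta\in Z_1\times\dots\times Z_n$ is $(s_1(\zeta_{\le1}),\dots,s_n(\zeta_{\le n}))$.
\end{definition}

Proposition~\ref{prop:balanced} follows at once from the next lemma.

\begin{lemma}\label{lem:grid}
For every shape, every $\Sigma$ and every $\eps>0$, there is a random grid of that shape whose tuple at each position is $(\Sigma,\eps)$-balanced.
\end{lemma}

The proof uses the amenability of affine groups in the following form.

\begin{lemma}\label{lem:folner}
Let $N\in R$ be nonzero and let $\eps>0$. Suppose we are given finitely many maps $w\mapsto\alpha w+\beta$ of $R/N$, with each $\alpha$ a unit, and finitely many residue classes modulo irreducible factors of $N$. Then some distribution on $R/N$ is $\eps$-invariant under all the maps and avoids all the classes.
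\end{lemma}

\begin{proof}
Let $M$ be large. Let $g$ be the product of the given units $\alpha$, raised to independent uniform powers in $[M]$. Let $\mathcal B$ consist of the given $\beta$ together with $1,\dots,M$. Take $w'$ independent of $g$ and $(1/M)$-invariant under $\beta/g_0$ for every $\beta\in\mathcal B$ and every possible value $g_0$ of $g$. Then $w=gw'$ is $(1/M)$-invariant under multiplication by each $\alpha$ and under translation by each element of $\mathcal B$. Hence it is $(2/M)$-invariant under the given maps.

The translates of a given class by $1,\dots,M$ are disjoint, so the class has probability at most $2/M$. Conditioning $w$ to avoid all the classes therefore changes its distribution by $O(1/M)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grid}]
We induct on the number of levels. With one level, \eqref{eq:balanced} is vacuous, and we take $s_1(z)=t+z+C$ for a large integer $C$.

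Now let the shape be $(Z_1,\dots,Z_{n+1})$, and put $Z=Z_1\times\dots\times Z_n$. We may assume that $\Sigma$ contains $X_1\cdots X_n$ and only shifts of level at most $n$. Let $D$ bound their degrees. Choose integers $\ell_\zeta$ such that the numbers $\ell_\zeta+z$, for $\zeta\in Z$ and $z\in Z_{n+1}$, are all distinct. Let $L$ be the largest of their absolute values, and put
\[
\eps'=\frac{\eps}{2(L+1)(n+2)}.
\]

\medskip\noindent\emph{Step 1: a larger grid.}
For $k=1,\dots,n$ in turn, let $Y_k$ be given by Lemma~\ref{lem:local} with parameters $D$, $m=|\Sigma||Y_1|\cdots|Y_{k-1}|$ and $\eps'$. Dilate $Y_k$ so that the sums $\zeta_k+\eta_k$ with $\zeta_k\in Z_k$ and $\eta_k\in Y_k$ are distinct. Put $Y=Y_1\times\dots\times Y_n$.

By induction there is a random grid of shape $(Z_1+Y_1,\dots,Z_n+Y_n)$ whose tuples are $(\Sigma,\eps)$-balanced. Call it the \emph{large grid} and fix an outcome of it. All later choices may depend on this outcome. For $\zeta\in Z$ and $\eta\in Y$, write $s_k(\zeta,\eta)$, $a_k(\zeta,\eta)$ and $\sigma(\zeta,\eta)$ for the values at position $\zeta+\eta$. Let $N$ be the product of all entries of the large grid, and put
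\[
Q_k(\zeta)=\prod_{\eta_{\le k}}s_k(\zeta,\eta),\qquad
Q(\zeta)=\prod_{k=1}^nQ_k(\zeta),\qquad
K(\eta)=\prod_{k=1}^n\prod_{\zeta_{\le k}}s_k(\zeta,\eta).
\]
The entries common to $Q(\zeta)$ and $K(\eta)$ have product $a_n(\zeta,\eta)$. Thus
\[
q(\zeta,\eta):=Q(\zeta)/a_n(\zeta,\eta)
\]
divides $N/K(\eta)$ and is coprime to $K(\eta)$.

\medskip\noindent\emph{Step 2: residues modulo $Q(\zeta)$.}
Fix $k$ and $\zeta_{\le k}$. We apply Lemma~\ref{lem:local} with $A=Y_1\times\dots\times Y_{k-1}$, writing $\alpha=\eta_{\le k-1}$, and with the moduli $p_{\alpha,\eta_k}=s_k(\zeta,\eta)$. For each pair $(\sigma,\alpha)\in\Sigma\times A$ we take the map
\[
\eta_k\longmapsto\sigma(\zeta,\eta)\bmod Q_k(\zeta).
\]
By (G2) this does not depend on the coordinates of $\zeta$ or $\eta$ beyond the $k$th. By (G2) and (G3) it is a polynomial in $\eta_k$ of degree at most $D$. Let $I_\alpha$ consist of the pairs $(\sigma,\alpha)$ with $\sigma$ of level at least $k$.

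We obtain distributions $\mu_k$ and $\nu_k$ on $R/Q_k(\zeta)$. The first depends only on $\zeta_{\le k}$ and $\eta_{\le k}$, and the second only on $\zeta_{\le k}$ and $\eta_k$. Using the Chinese remainder theorem, form the product distribution
\[
\mu^{\zeta,\eta}=\mu_1\otimes\dots\otimes\mu_n\quad\text{on }R/Q(\zeta).
\]
By Lemma~\ref{lem:local}(b), it is supported on the multiples of $a_n(\zeta,\eta)$. As $X_1\cdots X_n\in\Sigma$, it is also $n\eps'$-invariant under $a_n(\zeta,\eta)$.

We claim that if $\sigma\in\Sigma$ has level $k$, and $f_\eta:R/Q(\zeta)\to[0,1]$ depends only on $\eta_{\le k}$, then
\begin{equation}\label{eq:transfer}
\E_{\eta\in Y}\bigl|\mu^{\zeta,\eta}(F_\eta)\bigr|\le2n\eps',
\qquad\text{where }F_\eta(v)=f_\eta\bigl(v+\sigma(\zeta,\eta)\bigr)-f_\eta(v).
\end{equation}
Note that $F_\eta$ also depends only on $\eta_{\le k}$. Replace $\mu_j$ by $\nu_j$ for $j=n,n-1,\dots,k+1$ in turn. When $\mu_j$ is replaced, the other factors are $\mu_1,\dots,\mu_{j-1}$ and $\nu_{j+1},\dots,\nu_n$. Neither these factors nor $F_\eta$ depend on $\eta_j$. Integrate them out and apply Lemma~\ref{lem:local}(c), with the other coordinates of $\eta$ fixed. This shows that each replacement costs at most $\eps'$ on average over $\eta$. The resulting distribution $\mu_1\otimes\dots\otimes\mu_k\otimes\nu_{k+1}\otimes\dots\otimes\nu_n$ is $n\eps'$-invariant under $\sigma(\zeta,\eta)$, by parts (a) and (b). This proves \eqref{eq:transfer}.

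\medskip\noindent\emph{Step 3: the new grid.}
Choose $\eta\in Y$ uniformly. The entries of the new grid at levels $k\le n$ are the $s_k(\zeta,\eta)$. They inherit (G1)--(G3), and their product is $K(\eta)$. It remains to define level $n+1$. We identify a residue modulo a polynomial with its representative of smaller degree. This identification is additive.

Given $\eta$, sample one residue from $\mu_k$ for each $k$ and each $\zeta_{\le k}$, independently. Let $v_\zeta\in R/Q(\zeta)$ have the residues sampled for $\zeta_{\le1},\dots,\zeta_{\le n}$. Given $\eta$, it has distribution $\mu^{\zeta,\eta}$. For each $\eta$, fix a nonzero $\rho=\rho(\eta)\in R$ with
\[
\rho\equiv0\pmod{K(\eta)},\qquad\rho\equiv1\pmod{N/K(\eta)}.
\]
Below we choose random elements $w\in R/N$ and $u\in R$, independent of each other and of $(\eta,(v_\zeta)_\zeta)$. We also choose polynomials $\gamma_\zeta$ that depend only on $\zeta$ and the large grid. Abbreviating $a_n=a_n(\zeta,\eta)$ and $q=q(\zeta,\eta)$, define $w_\zeta\in R/N$ by
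\[
v_\zeta/a_n+qw_\zeta\equiv w\pmod{K(\eta)},\qquad w_\zeta\equiv w\pmod{N/K(\eta)}.
\]
Given $\eta$ and $v_\zeta$, the map $w\mapsto w_\zeta$ is an invertible affine map of $R/N$. Put
\begin{equation}\label{eq:new}
u_\zeta=w_\zeta+N(u+\gamma_\zeta),\qquad
s_{n+1}(\zeta,z)=v_\zeta/a_n+qu_\zeta+(\ell_\zeta+z)\rho .
\end{equation}

Let $\mathcal T$ be the finite set of quotients obtained on dividing $\sigma(\zeta,\eta)$ or $\rho(\eta)a_n(\zeta,\eta)$ by $Q(\zeta)$ with remainder, over all $\sigma\in\Sigma$, $\zeta\in Z$ and $\eta\in Y$. By Lemma~\ref{lem:folner}, choose $w$ to be $\eps'$-invariant under the elements of $\mathcal T$ and under all the finitely many possible maps $w\mapsto w_\zeta$. We also require it to avoid the following classes modulo each irreducible $\pi\mid N$:
\begin{enumerate}[(i)]
\item the class $w\equiv0$;
\item the class $v_\zeta/a_n+qw+\ell_\zeta+z\equiv0$, for every possible $(\eta,\zeta,z,v_\zeta)$ with $\pi\nmid K(\eta)Q(\zeta)$.
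\end{enumerate}
Choose $u$ to be $\eps'$-invariant under the quotients of the elements of $\mathcal T$ by $N$. Whatever $\gamma_\zeta$ is, the random polynomial
\[
U_\zeta=w+N(u+\gamma_\zeta)
\]
is then $2\eps'$-invariant under the elements of $\mathcal T$, and independent of $(\eta,v_\zeta)$. Given $(\eta,v_\zeta)$, the distribution of $u_\zeta$ is within $\eps'$ of that of $U_\zeta$.

Finally, take $\gamma_\zeta=\gamma+\lambda_\zeta$, where $\gamma=C(1+t+\dots+t^{D'})$ and the $\lambda_\zeta$ are positive integers. In \eqref{eq:new}, the coefficient $qN$ of $\gamma_\zeta$ is positive, and the remaining terms have finitely many possible values. So if $D'$ and then $C$ are large, every new entry is positive in every outcome, for any choice of the $\lambda_\zeta$.

Choose the $\lambda_\zeta$ one at a time, subject to the following rule. Let $\pi\nmid N$ be an irreducible polynomial dividing some $\rho(\eta)$, or dividing a possible value of some $s_{n+1}(\zeta',z')$ for which $\lambda_{\zeta'}$ has already been chosen. Then $\pi$ must not divide any possible value of any $s_{n+1}(\zeta,z)$. There are finitely many such $\pi$, and $qN$ is invertible modulo each of them. So the rule excludes only finitely many values of $\lambda_\zeta$.

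\medskip\noindent\emph{Step 4: the grid conditions.}
Condition (G3) is clear from \eqref{eq:new}. Every new entry is congruent to $w$ modulo $K(\eta)$. This gives (G2), and by (i) it shows that the new entries are coprime to the old ones. It remains to check that no irreducible $\pi\nmid K(\eta)$ divides two new entries.

Suppose first that $\pi\nmid N$. By the choice of the $\lambda_\zeta$, the two entries would have the same $\zeta$. Then $\pi$ would divide their difference $(z-z')\rho$, and this was also excluded.

Suppose next that $\pi\mid N$. Then $\pi$ divides a unique entry of the large grid, say of level $k$. If $\pi\nmid Q(\zeta)$, then $\pi\nmid s_{n+1}(\zeta,z)$ by (ii). If $\pi\mid Q(\zeta)$, then $\pi\mid q$ and $\pi\nmid a_n$, so
\[
s_{n+1}(\zeta,z)\equiv v_\zeta\,a_n(\zeta,\eta)^{-1}+\ell_\zeta+z\pmod\pi .
\]
All $\zeta$ with $\pi\mid Q(\zeta)$ have the same $\zeta_{\le k}$. They therefore have the same $v_\zeta$ modulo $\pi$, and by (G2) the same $a_n(\zeta,\eta)$ modulo $\pi$. The integers $\ell_\zeta+z$ are distinct, so at most one of these entries is divisible by $\pi$. This proves (G1).

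\medskip\noindent\emph{Step 5: balance.}
Fix a position $(\zeta,z)$. The first $n$ coordinates of its tuple form a mixture, over $\eta$, of tuples of the random large grid. So \eqref{eq:balanced} holds for $i\le n$. For $i=n+1$ it suffices to prove \eqref{eq:balanced} with the large grid fixed, and then $\phi$ is a function of $\eta$. By \eqref{eq:new},
\[
a_{n+1}=v_\zeta+Q(\zeta)u_\zeta+(\ell_\zeta+z)\rho a_n .
\]
Put $V=v_\zeta+Q(\zeta)U_\zeta$. Since $\rho\equiv1\pmod q$, we have $\rho a_n\equiv a_n\pmod{Q(\zeta)}$, and the quotient of $\rho a_n$ by $Q(\zeta)$ lies in $\mathcal T$. Hence, given $\eta$, the distribution of $V$ is $(n+2)\eps'$-invariant under $\rho a_n$. It follows that, given $\eta$, the distribution of $a_{n+1}$ is within $(1+L(n+2))\eps'$ of that of $V$.

Let $k$, $\sigma$ and $f$ be as in \eqref{eq:balanced}. For $v\in R/Q(\zeta)$, average over $U_\zeta$ to define
\[
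f_\eta(v)=\E\, f\bigl(s_1(\zeta,\eta),\dots,s_k(\zeta,\eta);\,v+Q(\zeta)U_\zeta\bigr).
\]
This function depends on $\eta$ only through $\eta_{\le k}$. Let $F_\eta$ be as in \eqref{eq:transfer}. By the invariance of $U_\zeta$ under $\mathcal T$, the conditional expectation given $\eta$ of
\[
f\bigl(s_1,\dots,s_k;V+\sigma(\zeta,\eta)\bigr)-f(s_1,\dots,s_k;V)
\]
is within $2\eps'$ of $\mu^{\zeta,\eta}(F_\eta)$. By \eqref{eq:transfer}, the left side of \eqref{eq:balanced} is therefore at most
\[
2\bigl(1+L(n+2)\bigr)\eps'+2\eps'+2n\eps'=\eps .\qedhere
\]
\end{proof}

\section{Finite Sums and Products in $T$}\label{sec:ramsey}

We use the multidimensional polynomial Szemer\'edi theorem in its standard finitary form.

\begin{theorem}[Bergelson--Leibman \cite{bl}]\label{thm:bl}
Let $\delta>0$, and let $p_1,\dots,p_j:\Z\to\Z^h$ be polynomial maps with integer coefficients that vanish at $0$. There is $M$ such that every $A\subseteq[M]^h$ with $|A|\ge\delta M^h$ contains $\{u,u+p_1(d),\dots,u+p_j(d)\}$ for some $u\in[M]^h$ and $d\in[M]$.
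\end{theorem}

A \emph{multiplier} is a monomial in $t,X_1,X_2,\dots$ with a positive rational coefficient. In this section $G$ is a finite set of multipliers, and $G_k$ is the set of those in $G$ that involve only $t,X_1,\dots,X_{k-1}$. Finite sets of shifts are assumed to contain $0$, and $\Sigma_k$ is the set of shifts in $\Sigma$ of level $k$.

\begin{definition}
Let $c$ be a coloring of $R$. A tuple $\s$ is \emph{$(G,\Sigma)$-stable at $i$} if
\[
c\Bigl(g(\s)\bigl(a_i+\sigma_k(\s)+\dots+\sigma_{i-1}(\s)\bigr)\Bigr)=c\bigl(g(\s)a_i\bigr)
\]
for all $1\le k<i$, all $g\in G_k$, and all $\sigma_j\in\Sigma_j$ $(k\le j<i)$.
\end{definition}

For $b\in\Q_{>0}^n$, write $b\s=(b_1s_1,\dots,b_ns_n)$. Passing from $\s$ to $b\s$ turns $a_i+\sigma(\s)$ into $b_1\cdots b_i\,(a_i+\sigma^*(\s))$, where
\[
\sigma^*=\sigma(t,b_1X_1,b_2X_2,\dots)/(b_1\cdots b_i)
\]
is a shift of the same level as $\sigma$. It changes a multiplier only by a positive rational factor. We record the consequence.
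\begin{itemize}
\item[$(*)$] Given $G$, $\Sigma$ and finitely many vectors $b$, there are finite sets $G^*$ and $\Sigma^*$ such that the following holds for each of these $b$. If $\s$ is $(G^*,\Sigma^*)$-stable at $i$, then $b\s$ is $(G,\Sigma)$-stable at $i$. If $\s$ is $(\Sigma^*,\eps)$-balanced, then $b\s$ is $(\Sigma,\eps)$-balanced.
\end{itemize}

We first obtain stability at the top index. What matters is that $M$ and $\delta$ do not depend on $\theta$.

\begin{lemma}\label{lem:top}
For all $r,n,G,\Sigma$ there are $M\in\N$, $\delta>0$ and a finite set of shifts $\Sigma'$ such that for every $\theta>0$ there is $\eps>0$ with the following property. Let $c$ be an $r$-coloring of $R$, and let $(s_1,\dots,s_{n+1})$ be $(\Sigma',\eps)$-balanced. Then, outside a set of values of $(s_1,\dots,s_n)$ of probability at most $\theta$, the following has conditional probability at least $\delta$: for some $d\in[M]^n$, the tuple
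\begin{equation}\label{eq:rescaled}
\bigl(d_1s_1,\ \dots,\ d_ns_n,\ s_{n+1}/(d_1\cdots d_n)\bigr)
\end{equation}
is $(G,\Sigma)$-stable at $n+1$.
\end{lemma}

\begin{proof}
For $k\le n$, split each $\sigma\in\Sigma_k$ into parts homogeneous in $X_k$. Each part is a shift of level $k$. List all the parts as $\tau_{k,1},\dots,\tau_{k,h}$, padding with zeros so that $h\ge1$ does not depend on $k$. Since $X_k\mid\sigma$, there is a polynomial map $p_\sigma:\Z\to\Z^h$ with integer coefficients and $p_\sigma(0)=0$ such that
\[
\sigma(t,X_1,\dots,X_{k-1},dX_k)=\sum_l p_\sigma(d)_l\,\tau_{k,l}.
\]
Put $\delta_0=1$. Given $\delta_{k-1}$, put $\delta_k'=\delta_{k-1}/r^{|G|}$. Let $M_k$ be given by Theorem~\ref{thm:bl} for the density $\delta_k'/4$ and the maps $p_\sigma$ with $\sigma\in\Sigma_k$, and put $\delta_k=\delta_k'/(8M_k^{h+1})$. Let $M=\max_kM_k$ and $\delta=\delta_n$. Let $\Sigma'$ consist of $0$ and all the shifts
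\[
\omega_{k,u}=\sum_lu_l\,\tau_{k,l}(t,d_1X_1,\dots,d_{k-1}X_{k-1},X_k)
\]
with $k\le n$, $u\in[M]^h$ and $d_1,\dots,d_{k-1}\in[M]$.

Given $d_1,\dots,d_n\in[M]$ and functions $\kappa_k:G_k\to[r]$, define $E_0=R$ and
\begin{align*}
E_k'&=\{v\in E_{k-1}:\ c(gv)=\kappa_k(g)\text{ for all }g\in G_k\},\\
E_k&=\{v\in R:\ v+\sigma\in E_k'\text{ for all }\sigma\in\Sigma_k\},
\end{align*}
where $g$ and $\sigma$ are evaluated at $(d_1s_1,\dots,d_ks_k)$. For fixed parameters, both sets depend on the tuple only through $s_1,\dots,s_k$. Also, $E_k'$ does not involve $d_k$.

Let $\mu$ be the conditional distribution of $a_{n+1}$ given $s_1,\dots,s_n$. Let $E$ be $E_k$ or $E_k'$, and let $\omega\in\Sigma'$ have level $k$. Applying \eqref{eq:balanced} with $f$ the indicator of $E$ and $\phi$ a suitable sign gives $\E|\mu(E-\omega(\s))-\mu(E)|\le\eps$. The number of choices of $E$, $\omega$ and the parameters is bounded in terms of $r,n,G,\Sigma$. So if $\eps$ is small enough, Markov's inequality shows that with probability at least $1-\theta$ we have
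\begin{equation}\label{eq:almost}
|\mu(E-\omega(\s))-\mu(E)|\le\delta
\end{equation}
for all these choices at once. Fix such $s_1,\dots,s_n$.

We choose $\kappa_k$ and $d_k$ successively so that $\mu(E_k)\ge\delta_k$. By the pigeonhole principle, some $\kappa_k$ gives $\mu(E_k')\ge\delta_k'$. For $v$ drawn from $\mu$, consider the set
\[
\{u\in[M_k]^h:\ v+\omega_{k,u}(\s)\in E_k'\}.
\]
By \eqref{eq:almost} its expected density is at least $\delta_k'/2$. So with probability at least $\delta_k'/4$ its density is at least $\delta_k'/4$. When this happens, Theorem~\ref{thm:bl} gives $u\in[M_k]^h$ and $d_k\in[M_k]$ such that the set contains $u+p_\sigma(d_k)$ for all $\sigma\in\Sigma_k$. This says exactly that $v+\omega_{k,u}(\s)\in E_k$. Some one pair $(u,d_k)$ therefore works with probability at least $\delta_k'/(4M_k^{h+1})=2\delta_k$. By \eqref{eq:almost}, this $d_k$ gives $\mu(E_k)\ge2\delta_k-\delta\ge\delta_k$.

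Thus $a_{n+1}\in E_n$ with conditional probability at least $\delta$. Suppose this happens. Since $0\in\Sigma$, we have $E_j\subseteq E_j'\subseteq E_{j-1}$ for every $j$. Adding $\sigma_n,\sigma_{n-1},\dots,\sigma_k$ in turn, we see that both $a_{n+1}$ and $a_{n+1}+\sigma_n+\dots+\sigma_k$ lie in $E_k'$. On that set $c(gv)$ is constant for each $g\in G_k$. The rescaling in \eqref{eq:rescaled} does not change $a_{n+1}$, so the rescaled tuple is stable at $n+1$.
\end{proof}

\begin{proposition}\label{prop:stable}
For all $r,n,G,\Sigma$ there are $\delta,\eps>0$, a finite set $B\subset\Q_{>0}^n$ and a finite set of shifts $\Sigma'$ with the following property. Let $c$ be an $r$-coloring of $R$, and let $\s\in R^n$ be $(\Sigma',\eps)$-balanced. Then with probability at least $\delta$ there is $b\in B$ such that $b\s$ is $(G,\Sigma)$-stable at every $i\le n$.
\end{proposition}

\begin{proof}
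The case $n=1$ is vacuous. To pass from $n$ to $n+1$, let $M$, $\delta_1$ and $\Sigma^1$ be given by Lemma~\ref{lem:top}. Let $G^*$ and $\Sigma^*$ be given by $(*)$ for the vectors in $[M]^n$. Apply the induction hypothesis to $(G^*,\Sigma^*)$, obtaining $\delta_0$, $\eps_0$, $B_0$ and $\Sigma^0$. For $b\in B_0$, put
\[
\s^b=\bigl(b_1s_1,\ \dots,\ b_ns_n,\ s_{n+1}/(b_1\cdots b_n)\bigr).
\]
By $(*)$, we can choose $\Sigma'\supseteq\Sigma^0$ so that every $\s^b$ is $(\Sigma^1,\eps)$-balanced whenever $\s$ is $(\Sigma',\eps)$-balanced. Take $\eps\le\eps_0$ small enough for Lemma~\ref{lem:top} with $\theta=\delta_0/(2|B_0|)$.

With probability at least $\delta_0/2$, the values $s_1,\dots,s_n$ are exceptional in Lemma~\ref{lem:top} for none of the $\s^b$, and some $b\in B_0$ makes $\s^b$ $(G^*,\Sigma^*)$-stable at every $i\le n$. Fix such values and such a $b$. With conditional probability at least $\delta_1$, some rescaling \eqref{eq:rescaled} of $\s^b$ is $(G,\Sigma)$-stable at $n+1$. By the choice of $G^*$ and $\Sigma^*$, it is also $(G,\Sigma)$-stable at every $i\le n$. So we may take $\delta=\delta_0\delta_1/2$, and let $B$ consist of the finitely many composite rescalings.
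\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Folkman's theorem, choose $h$ such that every $r$-coloring of $[h]$ admits $k_1<\dots<k_m$ whose nonempty subset sums lie in $[h]$ and have one color. By Ramsey's theorem, choose $n$ such that every $r$-coloring of the subsets of $[n]$ admits an $h$-element set in which the color of a subset depends only on its size.

Consider the monomials $x_j=tX_1\cdots X_j$, and write $x_S=\prod_{j\in S}x_j$. Call subsets $S_1,\dots,S_m$ of $[n]$ \emph{nested} if $|S_1|<\dots<|S_m|$ and $S_l=J_l\cup\{i_l\}$, where
\[
J_1<J_2<\dots<J_m<i_m<\dots<i_2<i_1 .
\]
Here $J<J'$ means that every element of $J$ is less than every element of $J'$, and $J_1$ may be empty. For nested sets put $y_l=x_{S_l}$ and $g_l=t\,x_{J_l}$, so that $y_l=g_lX_1\cdots X_{i_l}$. The multiplier $g_l$ involves only $t,X_1,\dots,X_{i_m-1}$.

If $l<l'$, then $g_l\mid g_{l'}$. Indeed, $|J_l|\le|J_{l'}|$, and $x_j\mid x_{j'}$ for all $j\in J_l$ and $j'\in J_{l'}$. Now let $P\in\mathcal P$ not involve the first $l$ variables. Group its monomials according to the least index $l'$ of a variable that occurs. The group for $l'$ is divisible by $y_{l'}$ and involves only $t,X_1,\dots,X_{i_{l'}}$. Hence
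\begin{equation}\label{eq:form}
y_l+P(y_1,\dots,y_m)=g_l\Bigl(X_1\cdots X_{i_l}+\sum_{l'>l}\sigma_{l'}\Bigr),
\end{equation}
where $\sigma_{l'}$ is a shift of level $i_{l'}$, and $i_m\le i_{l'}<i_l$. Let $G$ consist of all the multipliers $g_l$ that arise in this way. Let $\Sigma$ consist of $0$ and all the shifts $\sigma_{l'}$ that arise.

Apply Proposition~\ref{prop:stable} to $r,n,G,\Sigma$. By Proposition~\ref{prop:balanced}, there is a $(\Sigma',\eps)$-balanced random tuple $\s$ of positive polynomials. Let $\mathcal X$ be the finite set of tuples $b\s$, with $b\in B$ and $\s$ in the support. For every $r$-coloring $c$ of $R$, some member of $\mathcal X$ is $(G,\Sigma)$-stable at every $i\le n$. Evaluate all monomials at this tuple.

Color $S\subseteq[n]$ by $c(x_S)$, and pass to an $h$-element set $H$ in which the color depends only on $|S|$. Choose $k_1<\dots<k_m$ by Folkman's theorem for the resulting coloring of sizes. As $\sum k_l\le h$, there are nested sets $S_l\subseteq H$ with $|S_l|=k_l$. They are disjoint, so all nonempty subset products of $y_1,\dots,y_m$ have one color. By \eqref{eq:form} and stability at $i_l$, each $y_l+P(y_1,\dots,y_m)$ has the color of $y_l$. The $y_l$ are distinct, because $y_l$ vanishes to order exactly $k_l$ at $t=0$.

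It remains to clear denominators. Let $F_0$ be the set of all elements of the pattern, over all tuples in $\mathcal X$ and all nested families. This finite set does not depend on the coloring. Its members are nonzero, with nonnegative rational coefficients and zero constant term. Choose $\Lambda\in\N$ divisible by all denominators of these coefficients, and put
\[
F=\{f(\Lambda t):f\in F_0\}\subset T.
\]
Given an $r$-coloring of $F$, pull it back to $F_0$ and extend it arbitrarily to $R$. The argument above finds a monochromatic pattern in $F_0$. The ring automorphism $t\mapsto\Lambda t$ carries it to the required pattern in $F$.
\end{proof}

\section{Discussion and Open Problems}\label{sec:discussion}

A single finite set $F$ serves in every semi-ring at once.

\begin{corollary}
Let $F$ be as in Theorem~\ref{thm:main}, and let $u$ be an element of any semi-ring. Every $r$-coloring of $\{f(u):f\in F\}$ contains a monochromatic copy of the pattern in Theorem~\ref{thm:main}. Its variables are distinct if evaluation at $u$ is injective on $F$.
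\end{corollary}

\begin{proof}
Color $f\in F$ by the color of $f(u)$, and note that evaluation at $u$ preserves sums and products.
\end{proof}

This applies to every sufficiently large $u\in\N$, and to every nonconstant polynomial $u$ over a field of characteristic zero. Alweiss \cite{alweiss} conjectured that a polynomial pattern is partition regular over $T$ exactly when it is partition regular over $\N$. Corollary~\ref{cor:main} confirms this for Hindman's patterns, but we have no general transfer principle.

The defining property of $F$ can be checked in finite time, so a suitable $F$ is computable from $r$, $m$ and $\mathcal P$ by exhaustive search. Our proof does not give a primitive recursive bound. It uses the double induction of Lemma~\ref{lem:kakeya} with a degree $D$ that grows with $r$, and it uses Theorem~\ref{thm:bl} without bounds. For the pattern without $y$, the quantitative part of Alweiss's theorem is therefore not superseded. We expect it to extend.

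\begin{conjecture}
In Theorem~\ref{thm:main}, the degrees and coefficients of the members of $F$ can be bounded by a primitive recursive function of $r$, $m$ and $\mathcal P$.
\end{conjecture}

Our proof shifts the variables $y_l$ but not their products. To treat $y_1y_2+y_3$, for instance, we would need a multiplier involving levels above that of the shift, and \eqref{eq:balanced} does not allow this.

\begin{conjecture}
Theorem~\ref{thm:main} remains true if the pattern also includes $\prod_{l\in S}y_l+P(y_1,\dots,y_m)$ for every nonempty $S\subseteq[m]$ and every $P\in\mathcal P$ that does not involve the first $\max S$ variables.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{alweiss} R. Alweiss, \emph{Monochromatic sums and products of polynomials}, Discrete Analysis 2024:5, 7 pp.

\bibitem{alweissQ} R. Alweiss, \emph{Monochromatic sums and products over $\Q$}, arXiv:2307.08901.

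\bibitem{pet} V. Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems \textbf{7} (1987), 337--349.

\bibitem{bl} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. \textbf{9} (1996), 725--753.

\bibitem{bs} M. Bowen and M. Sabok, \emph{Monochromatic products and sums in the rationals}, arXiv:2210.12290.

\bibitem{grs} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley, 1990.

\bibitem{gs} B. Green and M. Sawhney, \emph{Bounds for monochromatic solutions to $\{x+y,xy\}$}, arXiv:2511.09365.

\bibitem{hindman} N. Hindman, \emph{Partitions and sums and products of integers}, Trans. Amer. Math. Soc. \textbf{247} (1979), 227--245.

\bibitem{moreira} J. Moreira, \emph{Monochromatic sums and products in $\N$}, Ann. of Math. \textbf{185} (2017), 1069--1090.

\bibitem{openai} OpenAI, \emph{Monochromatic finite sums and products in the positive integers}, preprint, 23 September 2026, \texttt{github.com/openai/math}.

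\bibitem{richter} F. K. Richter, \emph{Sums and products in sets of positive density}, preprint, 2025.

\bibitem{rt} F. K. Richter and K. Tsinas, \emph{Density regularity of $\{x,x+y,xy\}$ in the integers}, arXiv:2609.30410.

\bibitem{sawyer} E. Sawyer, \emph{Families of plane curves having translates in a set of measure zero}, Mathematika \textbf{34} (1987), 69--76.

\end{thebibliography}

\end{document}
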